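\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Zeros of Melnikov functions via the Hodge norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 34C07, 34C08; Secondary 34M35, 32G20}

\begin{abstract}
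Benditkis and Novikov bounded the number of zeros of the first non-zero Melnikov function $M_K$ of a polynomial Hamiltonian field of degree $n$, perturbed in degree $d$, by a double exponential. We give a short proof which uses only classical complex analysis and yields the bound $d\,(n+1)^{O(K)}$. It needs neither a Picard--Fuchs system nor the theorem of Binyamini, Novikov and Yakovenko. Their place is taken by Harnack's inequality for the period matrix of the level curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The infinitesimal Hilbert problem}
Hilbert asked for the largest number of limit cycles of a planar polynomial vector field of given degree; see \cite{Il} for the history. The infinitesimal version of his question deals with the equation
\begin{equation}\label{perturbed}
dH+\eps\omega=0,\qquad \omega=P\,dx+Q\,dy,\qquad H,P,Q\in\R[x,y],
\end{equation}
for small $\eps$. Throughout, $\deg H=n+1\ge2$ and $\deg P,\deg Q\le d$, where $d\ge1$.

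Fix a \emph{nest}, that is, a continuous family of closed trajectories $\delta_h\subset\{H=h\}$ of the unperturbed equation, with $h$ ranging over an interval. Limit cycles can be born from $\delta_h$ only at zeros of the Abelian integral $I(h)=\oint_{\delta_h}\omega$. Varchenko \cite{Va} and Khovanskii \cite{Kh} proved that the number of its isolated zeros is bounded in terms of $n$ and $d$. The first explicit bound is due to Binyamini, Novikov and Yakovenko.

\begin{theorem}[\cite{BNY}]\label{thm:BNY}
If $\deg\omega<\deg H$, then $I$ has at most $2^{2^{n^{O(1)}}}$ isolated zeros.
\end{theorem}

Binyamini and Dor \cite{BD} deduced from the same theory a bound which is linear in $d$ and a tower of five exponentials in $n$. When $I\equiv0$, the limit cycles are governed by terms of higher order in $\eps$.

\subsection{Melnikov functions and the main result}
\begin{definition}
Parametrize a transversal to the nest by $h=H$, and expand the return map of \eqref{perturbed} as
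\[
h\mapsto h+\eps M_1(h)+\eps^2M_2(h)+\cdots.
\]
The coefficient $M_k$ is the \emph{Melnikov function} of order $k$.
\end{definition}

Let $M_K$ be the first of these which is not identically zero. A change of transversal conjugates the return map by a map $h\mapsto h+O(\eps)$, so it does not affect $M_K$. Hence $M_K$ is real analytic on the whole nest. Using another coordinate on the transversal multiplies it by a non-vanishing factor. Its zeros bound the number of limit cycles born from a compact part of the nest \cite[\S26]{IY}.

Benditkis and Novikov \cite{BN} proved that $M_K$ has at most
\begin{equation}\label{BNbound}
2^{2^{d^{O(1)}n^{O(K)}}}
\end{equation}
isolated zeros. (For $n=1$ one must read $n^{O(K)}$ as $2^{O(K)}$, which is what their proof gives.) We prove their theorem in the following stronger form.

\begin{theorem}\label{thm:main}
The first non-zero Melnikov function $M_K$ has at most $d\,(n+1)^{CK}$ zeros on the nest, counted with multiplicities. Here $C$ is a computable absolute constant.
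\end{theorem}

No genericity of $H$ is assumed. Since $M_1=-I$, the case $K=1$ replaces the bound of Theorem~\ref{thm:BNY} by a polynomial one.

\subsection{The Hodge norm and the idea of the proof}
The proof in \cite{BN} writes $M_K$ through iterated integrals, constructs a Gauss--Manin connection for them over the space of all Hamiltonians, and estimates its degree and arithmetic size. It then applies the general theorem of \cite{BNY}, which rests in turn on effective real algebraic geometry.

Here $H$ stays fixed and no connection matrix is computed. Uniformity in $H$ comes from one fact: the logarithm of the Hodge norm of a cycle is a Lipschitz function for the hyperbolic metric of the base, with an absolute constant. This turns the norms of Wronskians of the branches of $M_K$ into single-valued subharmonic functions of logarithmic growth, and those satisfy a doubling inequality at every scale. Section~\ref{sec:general} derives a general bound on zeros from this observation. Section~\ref{sec:construction} constructs a space containing $M_K$, Section~\ref{sec:properties} checks that the bound applies to it, and Section~\ref{sec:proof} concludes.

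Most of the ingredients are known. Counting zeros of Abelian integrals by Wronskians and Jensen's formula goes back to \cite{IY95,NY}. Lemma~\ref{lem:var} contains Voorhoeve's Rolle theorem and a form of the index comparison of Khovanskii and Yakovenko \cite{Vo,KY}. Lemma~\ref{lem:annulus} is Petrov's argument in the version of Roitman and Yakovenko \cite{RY}, and long annuli are treated separately in \cite{BNY} as well. The finite dimension and moderate growth of the span of the branches of $M_K$ are due to Gavrilov and Iliev \cite{GI,Ga}. The straight transversal and the filtration by tensor powers of homology appear in \cite{BN}, and the description of holonomy by Taylor operators in \cite{MNOP}. The Lipschitz property of the Hodge norm is familiar from Teichm\"uller dynamics \cite{Fo}, and potential theory is used in \cite{EKMZ,DD} to compare the growth of a flat bundle with the degrees of its subbundles. Proposition~\ref{prop:unipotent} combines Borel's proof of the monodromy theorem \cite[Lemma~4.5]{Sch} with an argument of Dobrowolski \cite{Do}. What appears to be new is the use of slowly varying norms to count zeros of individual functions (Lemma~\ref{lem:doubling} and Proposition~\ref{prop:local}). We include proofs of all these steps.

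Implied constants are absolute and computable, except in asymptotic estimates near a singular point, where they may depend on all the data.

\section{Non-oscillation of multivalued functions}\label{sec:general}

Let $\Sigma\subset\C$ consist of $s\ge2$ points. Put $X=\C\setminus\Sigma$ and $r(t)=\dist(t,\Sigma)$. Let $t\colon\D\to X$ be the universal covering by the unit disc, $\Gamma$ its deck group, and $\rho$ the hyperbolic distance of curvature $-1$. Multivalued holomorphic functions on $X$ are elements of $\cO(\D)$, on which $\Gamma$ acts by monodromy. A prime always means $d/dt$.

\subsection{Admissible spaces}
\begin{definition}
An \emph{$A$-norm} on a finite-dimensional representation $E$ of $\Gamma$ is a family of Hermitian norms $\norm{\cdot}_z$, $z\in\D$, such that
\[
\norm{Tv}_{Tz}=\norm{v}_z,\qquad \norm{v}_z\le e^{A\rho(z,w)}\norm{v}_w
\qquad(v\in E,\ T\in\Gamma,\ z,w\in\D).
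\]
\end{definition}
Quotients inherit $A$-norms, the constants $A$ add under tensor products, and $\Lambda^kE$ has a $kA$-norm.

Near $\sigma\in\Sigma$ put $\eta=|t-\sigma|$, and near $\sigma=\infty$ put $\eta=1/|t|$. A function has \emph{growth at most $\mu$} if each of its branches is $O(\eta^{-\mu})$ in every sector with vertex in $\Sigma\cup\{\infty\}$.

\begin{definition}\label{def:admissible}
A $\Gamma$-invariant space $V\subset\cO(\D)$ of dimension $\ell$ is \emph{admissible}, with parameters $A,\mu\ge1$ and $L\ge2$, if the following hold.
\begin{itemize}
\item[(a)] There is an invariant filtration $0=V_0\subset V_1\subset\dots\subset V$ such that every $V_j/V_{j-1}$ has an $A$-norm.
\item[(b)] All elements of $V$ have growth at most $\mu$.
\item[(c)] If $X$ contains an annulus $R_1<|t-c|<R_2$ with $\log(R_2/R_1)\ge L$, then the eigenvalues of the monodromy of $V$ along it have modulus $1$.
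\end{itemize}
\end{definition}

\begin{theorem}\label{thm:general}
Let $V$ be admissible, and let $f\not\equiv0$ be real analytic on a segment $J\subset\R$. Assume that on each component of $J\setminus\Sigma$ it is a branch of an element of $V$. Then $f$ has $O\bigl(s^3\ell^2(\ell+L)(\ell+A+\mu)\bigr)$ zeros on $J$, counted with multiplicities.
\end{theorem}

The rest of this section proves Theorem~\ref{thm:general}.

\subsection{The doubling inequality}
Fix $w\in\D$, and put $t_0=t(w)$ and $R=r(t_0)/2$. We identify the disc $D=\{|t-t_0|\le R\}$ with its lift through $w$.

\begin{lemma}\label{lem:doubling}
Let $E$ have an $A$-norm, and let $W\colon E\to\cO(\D)$ be a non-zero equivariant linear map whose values have growth at most $\mu$, where $A,\mu\ge1$. For $a\in\D$ put
\[
u_a(z)=\log\max_{\norm{v}_a=1}|(Wv)(z)|.
\]
Then the mean of $\max_Du_w-u_w$ over the circle $|t-t_0|=R/2$ is $O(s(A+\mu))$.
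\end{lemma}

\begin{proof}
Let $\phi_a(z)=(z-a)/(1-\bar az)$, and define
\[
U(z)=\sup_{a\in\D}\bigl(u_a(z)+A\log|\phi_a'(z)|\bigr).
\]
We have $u_a\le u_z+A\rho(a,z)$ and $|\phi_a'(z)/\phi_z'(z)|=1-|\phi_a(z)|^2\le4e^{-\rho(a,z)}$. Therefore
\begin{equation}\label{sandwich}
U(z)=u_z(z)+A\log|\phi_z'(z)|+O(A).
\end{equation}
Thus $e^U$ is the supremum of the moduli of a locally bounded family of holomorphic functions, and $U$ is subharmonic. It is also $\Gamma$-invariant, so it is a function on $X$.

By the Schwarz lemma, $|\phi_z'(z)|\le1/r(t)$. In a sector at $\sigma\in\Sigma\cup\{\infty\}$, comparison with a punctured disc gives $\rho(z,w)\le\log\log(1/\eta)+O(1)$. So \eqref{sandwich} yields $U\le(\mu+A+o(1))\log(1/\eta)$. Hence
\[
\widetilde U=U+(\mu+A+1)\sum_{\sigma\in\Sigma}\log|t-\sigma|
\]
extends subharmonically to $\C$, and $\widetilde U\le q\log|t|$ for large $t$, where $q=(s+1)(\mu+A+1)$.

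The maximum of $\widetilde U$ on a circle centred at $t_0$ is a convex function of the logarithm of the radius, so its slope is at most $q$. Consequently the function $\max_D\widetilde U-\widetilde U$, which is non-negative and superharmonic on $D$, is at most $q\log4$ at some point with $|t-t_0|=R/4$. At this point the Poisson kernel of the circle $|t-t_0|=R/2$ is at least $1/3$. The mean of the function over that circle is therefore at most $3q\log 4$.

It remains to see that $\widetilde U=u_w+\mathrm{const}+O(q)$ on $D$. There $\rho(z,w)\le\log3$ by the Schwarz lemma, so \eqref{sandwich} gives $U=u_w+A\log|\phi_w'|+O(A)$. The oscillation of $\log|\phi_w'|$ on $D$ is $O(1)$ by Koebe's distortion theorem, since $\phi_w$ is univalent on $|t-t_0|<2R$. The oscillation of each $\log|t-\sigma|$ is $O(1)$ as well.
\end{proof}

\subsection{Variation of argument}
Let $\gamma$ be an arc of a circle, making at most one turn. For $g$ holomorphic and without zeros on $\gamma$, put $\Var g=\int_\gamma|d\arg g|$. We also put $\Var0=0$.

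\begin{lemma}\label{lem:var}
\textup{(i)} Let $g$ be holomorphic on $D$, with $\max_D|g|\le e^b|g(t_1)|$. If $t_1$ and $\gamma$ lie in $|t-t_0|\le R/2$, then $\Var g=O(b)$.

\textup{(ii)} If $g$ and $g'$ have no zeros on $\gamma$, then $\Var g\le\Var g'+3\pi$.
\end{lemma}

\begin{proof}
(i) Normalize so that $D$ is the unit disc and $\max_D|g|=1$. By Jensen's formula $g$ has $O(b)$ zeros in $|t|<3/4$. On this smaller disc write $g$ as the Blaschke product of these zeros times $e^\psi$. Then $\re\psi\le0$ and $\re\psi(t_1)\ge-b$, so $\psi'=O(b)$ on $|t|\le1/2$ by Harnack's inequality. Each Blaschke factor maps $\gamma$ to an arc of a circle or a line, so it contributes at most $2\pi$.

(ii) Parametrize $\gamma$, and put $\alpha=\arg g$ and $\beta=\arg\dot g$. Then $\dot\alpha$ has the sign of $\sin(\beta-\alpha)$. Hence $\theta=\arccos\cos(\beta-\alpha)\in[0,\pi]$ satisfies $\dot\theta\le|\dot\beta|-|\dot\alpha|$ almost everywhere. Integrating, we get $\Var g\le\int|\dot\beta|+\pi\le\Var g'+3\pi$.
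\end{proof}

From now on $V$ is admissible, and $B=s\ell^2(\ell+A+\mu)$.

\begin{proposition}\label{prop:local}
Let $t_0\in X$, let $\gamma$ lie in $|t-t_0|<r(t_0)/4$, and let $f$ be a branch of an element of $V$ without zeros on $\gamma$. Then $\Var f=O(B)$.
\end{proposition}

\begin{proof}
Let $w$ and $D$ be as above, with $w$ corresponding to the given branch. For $1\le k\le\ell$ choose $j$ with $k_0:=\dim V_{j-1}<k\le\dim V_j$, and consider
\[
E_k=\Lambda^{k_0}V_{j-1}\wedge\Lambda^{k-k_0}V_j\ \cong\ \Bigl(\bigotimes_{i<j}\det(V_i/V_{i-1})\Bigr)\otimes\Lambda^{k-k_0}(V_j/V_{j-1}).
\]
This invariant subspace of $\Lambda^kV$ has a $kA$-norm. The Wronskian is a non-zero equivariant map $W\colon E_k\to\cO(\D)$, and its values have growth at most $k\mu+k^2$ by Cauchy's inequalities. Let $u^{(k)}$ be the corresponding function $u_w$ of Lemma~\ref{lem:doubling}. Summing the means over $k$, we find a point $t_1$ with $|t_1-t_0|=R/2$ and
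\begin{equation}\label{goodpoint}
\sum_{k=1}^\ell\Bigl(\max_Du^{(k)}-u^{(k)}(t_1)\Bigr)=O(B).
\end{equation}

In particular, the Wronskian of each $V_j$ is non-zero at $t_1$. So the elements of $V_j$ vanishing at $t_1$ to order at least $\dim V_{j-1}$ form a complement to $V_{j-1}$, which we identify with $V_j/V_{j-1}$. Orthonormalize in each complement with respect to $\norm{\cdot}_w$, starting from the highest order of vanishing. This gives a basis $f_1,\dots,f_\ell$ of $V$, compatible with the filtration, with $f_k=O((t-t_1)^{k-1})$.

The wedge monomials in the $f_i$ which lie in $E_k$ form an orthonormal basis of $E_k$. Apart from $f_1\wedge\dots\wedge f_k$, each contains some $f_i$ with $i>k$, so its Wronskian vanishes at $t_1$. Thus $W_k=W(f_1,\dots,f_k)$ satisfies $\log|W_k|\le u^{(k)}$, with equality at $t_1$.

Put $g_k=W(f_1,\dots,f_k,f)$ and $W_0=1$, so that $g_0=f$ and $g_\ell=0$. An arbitrarily small shift of $\gamma$ makes it avoid all isolated zeros of the $W_k$ and $g_k$. Then \eqref{goodpoint} and Lemma~\ref{lem:var}(i) give $\sum_k\Var W_k=O(B)$. The classical identity $(g_{k-1}/W_k)'=W_{k-1}g_k/W_k^2$ and Lemma~\ref{lem:var}(ii) give
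\[
\Var g_{k-1}\le\Var g_k+3\Var W_k+\Var W_{k-1}+3\pi.
\]
This also holds if $g_k\equiv0$, since then $g_{k-1}$ is a constant multiple of $W_k$. Now sum over $k$.
\end{proof}

We shall use two consequences, for any branch $f\not\equiv0$ of an element of $V$.
\begin{itemize}
\item[(Z)] By the argument principle, $f$ has $O(B)$ zeros in $|t-t_0|\le r(t_0)/5$.
\item[(C)] Suppose that $r(t)\ge|t-c|/2$ on a circle centred at $c$, and that $f$ does not vanish along one turn of it. Then $\Var f=O(B)$ on this turn, because it splits into $O(1)$ arcs to which the proposition applies.
\end{itemize}

\subsection{Long annuli}
\begin{lemma}\label{lem:annulus}
Let $c\in\R$ and $a<b$, and suppose that $X$ contains the annulus $a-L<\log|t-c|<b+L$. Let $f\not\equiv0$ be a branch of an element of $V$ which is real on one of the two segments $\{c\pm e^\xi: a\le\xi\le b\}$. Then $f$ has $O(\ell B)$ zeros on this segment.
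\end{lemma}

\begin{proof}
Use the coordinate $\zeta$ with $t=c\pm e^\zeta$. The monodromy along the annulus becomes the shift $T$ by $2\pi i$. By (c), its eigenvalues on $V$ are $e^{2i\theta_1},\dots,e^{2i\theta_\ell}$ with real $\theta_j$. Put $g_0=f$ and
\[
g_j(\zeta)=\frac{1}{2i}\Bigl(e^{-i\theta_j}g_{j-1}(\zeta+\pi i)-e^{i\theta_j}g_{j-1}(\zeta-\pi i)\Bigr).
\]
Then $g_j$ is a vertical translate of a constant multiple of $\prod_{k\le j}(T-e^{2i\theta_k})f\in V$. In particular $g_\ell=0$. By induction, $g_j(\xi)=\im\bigl(e^{-i\theta_j}g_{j-1}(\xi+\pi i)\bigr)$ for real $\xi$.

Enlarge $[a,b]$ slightly, so that no $g_j\not\equiv0$ vanishes on the vertical sides of the rectangle $[a,b]\times[-\pi,\pi]$. Let $Z_j$ be the number of zeros of $g_j$ on $[a,b]$, with $Z_j=0$ if $g_j\equiv0$. Apply the argument principle to $g_{j-1}\not\equiv0$ in the rectangle, taking principal values at zeros on the horizontal sides; such zeros then count with weight $1/2$.

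The vertical sides contribute $O(B)$ by (C). The top side contributes the increment of the argument of $e^{-i\theta_j}g_{j-1}(\xi+\pi i)/q(\xi)$, where the real polynomial $q$ cancels the zeros on that side. The imaginary part of this function is $g_j/q$, which either vanishes identically or has at most $Z_j$ zeros. So the increment is at most $\pi(Z_j+1)$. The bottom side is symmetric. Hence $Z_{j-1}\le Z_j+O(B)$, and $Z_0=O(\ell B)$.
\end{proof}

\subsection{Counting the zeros}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
At each of the at most $s$ points of $J\cap\re\Sigma$, the multiplicity of $f$ is $O(B)$: apply (C) to a small circle around the point. Split the rest of $J$ into at most $2s$ intervals, each lying on one side of a point $c\in\re\Sigma$ which is a nearest point of $\re\Sigma$ for the whole interval.

On such an interval $r(t)\ge|t-c|$. Use the coordinate $\xi=\log|t-c|$. By (Z), a piece of length $1$ in $\xi$ carries $O(B)$ zeros. So there are $O(sLB)$ zeros within distance $L$ of the numbers $\log|\sigma-c|$, $\sigma\in\Sigma\setminus\{c\}$. What remains consists of at most $s+1$ intervals, and Lemma~\ref{lem:annulus} applies to every segment in them. The total is $O(s^2(L+\ell)B)$.
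\end{proof}

\section{Construction of the space of Melnikov functions}\label{sec:construction}

\subsection{The family of curves}\label{ssec:family}
Assume that $y^{n+1}$ occurs in $H$ with a non-zero coefficient. Our base is the line $\{x=0\}$, with points $p_t=(0,t)$. Let $\Delta(x,h)=\Res_y(H-h,H_y)$. Up to a constant factor this is $\prod_iH_y(x,y_i)$, taken over the roots $y_i$ of $H(x,y)=h$. The polynomial $\Delta_0(x,t)=\Delta(x,H(p_t))$ has degree at most $n(n+1)$, and $\Delta_0(0,t)\not\equiv0$.

Let $S(x,t)$ be the square-free part of $x\Delta_0$. Let $\Sigma$ consist of $0$, $1$ and the zeros of $\Res_x(S,S_x)$, so that $s=O(n^4)$. For $t\in X$ the polynomial $S(\cdot,t)$ has constant degree and simple roots $b_0=0,b_1(t),\dots,b_m(t)$. Here $m\le n(n+1)$, and $b_1,\dots,b_m$ are the distinct roots of $\Delta_0(\cdot,t)$. In particular $H_y(p_t)\ne0$, so $h=H(p_t)$ is a local coordinate on $X$.

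Let $C_t$ be the connected component of $p_t$ in
\[
\{H=H(p_t)\}\setminus\{x=b_1(t),\dots,b_m(t)\}.
\]
It is an unramified covering of $\C\setminus\{b_1,\dots,b_m\}$ of degree at most $n+1$. Hence the pointed curves $(C_t,p_t)$ form a topologically locally trivial family over $X$. Filling in the punctures, with roots of $x-b_i(t)$ and of $1/x$ as local coordinates, gives a holomorphic family of compact Riemann surfaces $\overline C_t$.

Over $\D$ the groups $\pi_1(C_t,p_t)$ are identified with one free group $G$, of rank at most $N=(n+1)^3$. The group $\Gamma$ acts on $G$, and therefore on $\cH=H_1(C_t,\C)$.

\subsection{Holonomy and the group algebra}
Where $H_y\ne0$, the functions $x$ and $h=H$ are local coordinates, and \eqref{perturbed} becomes
\begin{equation}\label{ode}
\frac{dh}{dx}=\eps\,\frac{QH_x-PH_y}{H_y+\eps Q},\qquad y=y(x,h).
\end{equation}
Integration along a loop $\delta\in G$ gives its holonomy $h\mapsto h+\sum_k\eps^kM_k^\delta$. The coefficients $M_k^\delta$ belong to $\cO(\D)$, and $\delta\mapsto M_k^\delta$ is $\Gamma$-equivariant. Let $V$ be the span of the functions $M_K^\delta$, $\delta\in G$.

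\begin{proposition}\label{prop:filtration}
The space $V$ has an invariant filtration whose successive quotients are quotients of $\cH^{\otimes j}$, $j=1,\dots,K$. In particular $\ell\le KN^K$.
\end{proposition}

\begin{proof}
Composition with the holonomy of $\delta$, expanded by Taylor's formula in $h$, is a $\C[\eps]$-linear operator $\delta^*$ on $\cO(\D)[\eps]/(\eps^{K+1})$. It is the identity modulo $\eps$. These operators define a representation of the group algebra $\C G$, in which the augmentation ideal $\mathfrak m$ raises the order in $\eps$. So $\mathfrak m^{K+1}$ acts by zero. Since $M_K^\delta$ is the coefficient of $\eps^K$ in $(\delta^*-1)h$, the space $V$ is an equivariant image of $\mathfrak m/\mathfrak m^{K+1}$. Finally, $\mathfrak m/\mathfrak m^2\cong\cH$, and multiplication maps $\cH^{\otimes j}$ onto $\mathfrak m^j/\mathfrak m^{j+1}$.
\end{proof}

\section{Properties of the space}\label{sec:properties}

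We check the three conditions of Definition~\ref{def:admissible}.

\subsection{Norms}
\begin{proposition}\label{prop:norm}
The representation $\overline{\cH}=H_1(\overline C_t,\C)$ has a $\frac12$-norm, and $V$ satisfies \textup{(a)} with $A=K$.
\end{proposition}

\begin{proof}
For a real class $\delta$, let $\norm{\delta}_z$ be the maximum of $|\int_\delta\alpha|$ over holomorphic $1$-forms $\alpha$ on $\overline C_{t(z)}$ with $\frac i2\int\alpha\wedge\bar\alpha=1$. This is the Hodge norm. It is Euclidean and equivariant.

Complete $\delta\ne0$ to a real symplectic basis in which it is the first $a$-cycle, and let $\tau(z)$ be the normalized period matrix in this basis. It is holomorphic in $z$. By Riemann's bilinear relations $\tau$ is symmetric, and the form with vector of $a$-periods $c$ has $\frac i2\int\alpha\wedge\bar\alpha=c^*(\im\tau)c$. Thus
\[
\norm{\delta}_z^{-2}=\min_{c_1=1}\,c^*\bigl(\im\tau(z)\bigr)c.
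\]
For each $c$ the function being minimized is positive and harmonic on $\D$. By Harnack's inequality, its values at $z$ and $w$ differ by a factor of at most $e^{\rho(z,w)}$. The same is then true of the minimum. So the Hermitian extension of the Hodge norm is a $\frac12$-norm.

The kernel $\cH_0$ of $\cH\to\overline{\cH}$ is spanned by the small loops around the punctures, which $\Gamma$ permutes. Hence it has an invariant norm independent of $z$. Now $\cH^{\otimes j}$ has an invariant filtration whose quotients are tensor products of $j$ factors, each equal to $\cH_0$ or $\overline{\cH}$. These have $\frac j2$-norms, and Proposition~\ref{prop:filtration} gives (a).
\end{proof}

\subsection{Quasi-unipotency}
\begin{proposition}\label{prop:unipotent}
The space $V$ satisfies \textup{(c)} with $L=120N^2$.
\end{proposition}

\begin{proof}
The middle circle of the annulus has hyperbolic length at most $2\pi^2/L$ in the annulus, and hence in $X$. So the corresponding $T\in\Gamma$ moves some point of $\D$ by at most this distance. By Proposition~\ref{prop:norm}, the eigenvalues of $T$ on $\overline{\cH}$ satisfy $|\lambda|\le e^{\pi^2/L}\le e^{1/(12N^2)}$. Those on $\cH_0$ have modulus $1$.

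On $\cH$ the operator $T$ is given by an invertible integer matrix of size at most $N$. Take a prime $p$ with $6N<p<12N$. For $1\le j\le N$, the integers $\tr T^{jp}$ and $\tr T^j$ are congruent modulo $p$ and have modulus less than $3N$, so they are equal. Therefore $T^p$ and $T$ have the same characteristic polynomial. Thus $\lambda\mapsto\lambda^p$ permutes the eigenvalues, and they are roots of unity. By Proposition~\ref{prop:filtration}, the eigenvalues on $V$ are products of these.
\end{proof}

\subsection{Regularity}
\begin{proposition}\label{prop:growth}
The space $V$ satisfies \textup{(b)} with $\mu=Kd\,(n+1)^{O(1)}$.
\end{proposition}

\begin{proof}
Fix $\delta\in G$ and $\sigma\in\Sigma\cup\{\infty\}$. By compactness it suffices to estimate $M_K^\delta$ in a narrow sector around an arbitrary ray from $\sigma$. All inequalities below hold for sufficiently small $\eta$. The exponents $\nu,\kappa_1,\kappa_2,\kappa_3$ depend only on $n$ and are of size $(n+1)^{O(1)}$.

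Each difference $b_i-b_j$, $i\ne j$, is a non-zero root $u$ of $\Res_x(S(x,t),S(x+u,t))$, a non-zero polynomial of degree $O(n^4)$ in $(u,t)$. By Newton's polygon, the leading exponent of its Puiseux series at $\sigma$ has modulus $O(n^4)$. In a narrow sector the arguments of these differences are nearly constant. So, after a fixed rotation of the $x$-plane, we have $|b_i|\le\eta^{-\nu}$, and the real parts of $b_0,\dots,b_m$ differ pairwise by at least $2\eta^\nu$.

For $i\ge1$ consider the following loop. It goes from $0$ straight down to the line $\im x=-2\eta^{-\nu}$, along this line, straight up to the circle $|x-b_i|=\eta^\nu$, around the circle, and back. These loops generate $\pi_1(\C\setminus\{b_1,\dots,b_m\},0)$ and depend continuously on $t$, so the projection of $\delta$ is a fixed word in them. Thus we may represent $\delta$ by a loop whose projection has length $O(\eta^{-\nu})$ and stays at distance at least $\eta^\nu$ from $b_1,\dots,b_m$.

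Put $h_0=H(p_t)$. Factoring $\Delta_0$ as a polynomial in $x$, we see that $|\Delta(x,h_0)|\ge2\eta^{\kappa_1}$ along this loop. Since $\Delta$ is a polynomial of degree $O(n^2)$, we still have $|\Delta(x,h)|\ge\eta^{\kappa_1}$ on a tube $|h-h_0|\le\eta^{\kappa_2}$ around the loop. So $y(x,h)$ is holomorphic on the tube. There all the roots satisfy $y_i=O(1+|x|+|t|)$. This bounds every factor $H_y(x,y_i)$ of $\Delta$ from above by a power of $\eta$, and hence also from below. It also bounds $H_x$, $P$ and $Q$ from above.

It follows that for $|\eps|\le\eta^{\kappa_3d}$ the modulus of the right-hand side of \eqref{ode} on the tube, multiplied by the length of the projected loop, is less than $\eta^{\kappa_2}$. The solution starting at $h_0$ therefore stays in the tube. So the holonomy is holomorphic in $\eps$ on this disc and differs from $h_0$ by at most $1$. Cauchy's inequality gives $|M_K^\delta|\le\eta^{-K\kappa_3d}$.
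\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It suffices to count the zeros on a compact part of the nest, which sweeps out a closed annulus. Choose real affine coordinates such that the origin lies inside its inner boundary and $y^{n+1}$ occurs in $H$. The line $\{x=0\}$ then contains a segment $\{p_t:t\in J\}$ which lies in the annulus and joins its two boundary curves. This segment meets every trajectory in the annulus. So the real analytic function $f(t)=M_K(H(p_t))\not\equiv0$ has at least as many zeros on $J$, with multiplicities, as $M_K$ has on the chosen part of the nest.

For $t\in J\setminus\Sigma$ the line is transversal to the closed trajectory through $p_t$. This trajectory lies in the smooth part of the complex level curve. We can therefore push it off the finitely many points over $b_1(t),\dots,b_m(t)$ without changing its holonomy, and we obtain a loop $\delta\in G$. Since $M_K$ does not depend on the transversal, $f=M_K^\delta$ near $t$, and hence on the whole component of $J\setminus\Sigma$ containing $t$.

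By Sections~\ref{sec:construction} and~\ref{sec:properties}, the space $V$ is admissible with
\[
s=O(n^4),\quad \ell\le K(n+1)^{3K},\quad A=K,\quad L=120(n+1)^6,\quad \mu=Kd\,(n+1)^{O(1)}.
\]
By Theorem~\ref{thm:general}, the number of zeros of $f$ on $J$ is
\[
O\bigl(s^3\ell^2(\ell+L)(\ell+A+\mu)\bigr)\le d\,(n+1)^{CK}.
\]
This proves Theorem~\ref{thm:main}, and with it the bound \eqref{BNbound}. \qed

\end{document}
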